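\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{A sharp criterion for the blow up rates of equivariant critical Schr\"odinger maps}
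\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study 1-equivariant Schr\"odinger maps from $\R^{2+1}$ to $S^2$ whose energy is close to that of the degree one harmonic map. We prove that a regularly varying function $\mu(t)$ is the concentration scale of a solution blowing up at $t=0$ if and only if
$$\int_0\frac{\mu(t)^2}{t^2}\ln^2\Big(e+\frac t{\mu(t)^2}\Big)dt<\infty .$$
In particular, the scale $t^{1/2+\nu}$, obtained by Perelman for $\nu>1$, occurs exactly when $\nu>0$, and $t^{1/2}|\ln t|^{-a}$ occurs exactly when $a>1/2$. The condition is necessary without any assumption on the form of the scale.
\end{abstract}

\section{Introduction}
\subsection{Setting of the problem and statement of the results}

The Schr\"odinger map equation
\begin{equation}\label{SM}
u_t=u\times\Delta u,\qquad u(x,t)\in S^2\subset\R^3,\quad x\in\R^2,
\end{equation}
has the conserved and scale invariant energy $E(u)=\frac12\int|\nabla u|^2dx$. Let $k=(0,0,1)$ and $Ru=k\times u$, and let $(r,\theta)$ be polar coordinates. We work with 1-equivariant maps $u=e^{\theta R}v(r)$, for which
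\begin{equation}\label{bog}
E(u)=\pi\int_0^\infty\Big|v_r-\frac{k-v_3v}r\Big|^2r\,dr+2\pi\big(v_3(\infty)-v_3(0)\big).
\end{equation}
Let $\Sigma$ be the set of such maps with finite energy, $v(0)=-k$ and $v(\infty)=k$, endowed with the $\dot H^1$ distance. The minimum of $E$ on $\Sigma$ is $4\pi$. It is attained at the rotations and dilations of
$$\phi(x)=e^{\theta R}\Big(\frac{2r}{r^2+1},\,0,\,\frac{r^2-1}{r^2+1}\Big).$$
The \emph{scale} $s(u)$ of $u\in\Sigma$ is the smallest zero of $v_3$. If $E(u)$ is close to $4\pi$, then $u$ is uniformly close to some $e^{\alpha R}\phi(x/\mu)$, and all zeros of $v_3$ are comparable to $\mu$. We place the blow up time at $t=0$ and consider $t>0$.

Smooth local solutions of \eqref{SM} were constructed in \cite{SSB,DW,McG}. Gustafson, Kang and Tsai \cite{GKT} proved local well-posedness in $\Sigma$ near the minimal energy, and showed that a blow up solution satisfies $s(u(t))\le C\sqrt t$. There is no blow up near the harmonic maps in the higher equivariance classes \cite{GKT,GNT,BPT}, whereas $\phi$ is unstable in $\dot H^1$ \cite{BT}. Merle, Rapha\"el and Rodnianski \cite{MRR} found smooth solutions that concentrate $\phi$ at the scale $t|\ln t|^{-2}$. Perelman \cite{P} obtained the scales $t^{1/2+\nu}$, with rotation angle $\alpha_0\ln t$, for all $\nu>1$. Recently Jendrej, Xu, Yuan and Zhao \cite{JXYZ} obtained smooth solutions with the scales $t^j|\ln t|^{-2j/(2j-1)}$, $j=1,2,\dots$. All these scales are $o(t)$. To our knowledge, no rate between $t$ and $\sqrt t$ had been either constructed or excluded. For critical wave equations, the Krieger--Schlag--Tataru construction \cite{KST} has been extended to the full range of powers \cite{KS,GaK} and to some oscillating laws \cite{DHKS}. Kim, Kwon and Oh \cite{KKO} obtained the optimal range, up to the endpoint, for the self-dual Chern--Simons--Schr\"odinger equation.

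We show that the possible rates for \eqref{SM} are governed by the condition
\begin{equation}\label{crit}
\int_0\frac{\mu(t)^2}{t^2}\ln^2\Big(e+\frac t{\mu(t)^2}\Big)dt<\infty .
\end{equation}
Throughout, $\chi$ is a smooth nonincreasing function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\begin{theorem}\label{T1}
Let $\mu>0$ and $\alpha$ be smooth real functions on $(0,1]$. Set $Z=\mu e^{i\alpha}$ and $\beta=tZ'/Z$. Assume \eqref{crit} and
\begin{equation}\label{hyp}
(t\partial_t)^j\beta\in L^\infty\quad(j\ge0),\qquad \lim_{t\to0}t\beta'(t)=0,\qquad\liminf_{t\to0}\re\beta(t)\ge\tfrac12 .
\end{equation}
Then for every $\delta>0$ there are $t_0>0$ and a solution $u\in C((0,t_0],\Sigma)$ of \eqref{SM} with $E(u)\le4\pi+\delta$ such that
$$u(x,t)=e^{\alpha(t)R}\phi\big(x/\mu(t)\big)+\zeta(x,t),\qquad\|\zeta(t)\|_{\dot H^1}\le\delta,$$
and $\zeta(t)\to u^*-k$ in $\dot H^1$ as $t\to0$. Here $u^*=e^{\theta R}v^*$ is given, with a small $r_0>0$, by
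\begin{equation}\label{rad}
w^*(r):=\frac{v^*_1+iv^*_2}{1+v^*_3}=\chi\Big(\frac r{r_0}\Big)\frac{Z(r^2)\,\ln\big(r^2/\mu(r^2)^2\big)}{r\,(4i)^{\beta(r^2)}\,\Gamma(\beta(r^2))}.
\end{equation}
If $\liminf_{t\to0}\re\beta>1$, then also $u\in C((0,t_0],\dot H^2)$.
\end{theorem}

\begin{theorem}\label{T2}
There are $\delta_1,C>0$ with the following property. If $u\in C((0,t_0],\Sigma)$ solves \eqref{SM}, blows up at $t=0$, and $E(u)<4\pi+\delta_1$, then
$$\int_0^{t_0}\frac{s(u(t))^2}{t^2}\ln^2\Big(e+\frac t{s(u(t))^2}\Big)dt\le C\big(E(u)-4\pi\big).$$
\end{theorem}

A positive measurable function $\mu$ is \emph{regularly varying} at $0$ if $\mu(ct)/\mu(t)$ has a finite positive limit as $t\to0$ for every $c>0$.

\begin{corollary}\label{cor}
Let $\mu$ be regularly varying at $0$, with $\mu(t)\to0$, and let $\alpha_0\in\R$. There is a solution in $\Sigma$ with $E(u)<4\pi+\delta_1$ such that $u(t)-e^{\alpha_0(\ln t)R}\phi(\cdot/\mu(t))$ converges in $\dot H^1$ as $t\to0$ if and only if \eqref{crit} holds.
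\end{corollary}

\begin{remark}
The scale $t^{1/2+\nu}$ thus occurs if and only if $\nu>0$, and then \eqref{rad} gives $u^*-k\in H^{1+2\nu-}$, as in \cite{P}. The scale $t^{1/2}|\ln t|^{-a}$ occurs if and only if $a>1/2$, and $t^{1/2}|\ln t|^{-1/2}(\ln|\ln t|)^{-a}$ occurs if and only if $a>3/2$. Since $\beta$ need not converge, Theorem \ref{T1} also gives solutions for which $\ln\mu(t)/\ln t$ oscillates between any two numbers larger than $1/2$.
\end{remark}

\begin{remark}
The convergence in Theorem \ref{T1} is in the energy space. This cannot be improved for the whole class, since in the logarithmic examples $u^*$ lies in no $\dot H^{1+\epsilon}$. For their particular rates, \cite{MRR,P,JXYZ} prove more regularity (smooth data, or $\dot H^3$ solutions with a remainder small in $\dot H^2$). We do not recover that information.
\end{remark}

\subsection{Strategy of the proof}
We use the generalized Hasimoto transform of \cite{CSU,GKT,BT}. It replaces $u$ by a function $q$, small in $L^2$, which solves a Schr\"odinger equation with a repulsive potential. For $\mu\ll r\ll\sqrt t$ one expects $q\approx iZ'\ln(r^2/\mu^2)$, up to a constant phase. The radiation must therefore have size $|Z'|\ln(t/\mu^2)$ at $r\sim\sqrt t$, and \eqref{crit} says that it has finite energy.

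In Section 2 we build an approximate solution in the three regions used in \cite{P}. We start from the radiation, as Jendrej, Lawrie and Rodriguez \cite{JLR} and Kim, Kwon and Oh \cite{KKO} do; a relation similar to \eqref{rad} appears in \cite{KKO}. The parameter $\mu^2/t$ may be only logarithmically small, so expanding in it cannot produce the errors $O(t^N)$ on which \cite{P} relies. In Section 3 we instead measure the remainder by its pseudo-conformal energy \cite{GV}, which is insensitive to outgoing waves emitted at earlier times. The critical terms are absorbed by a virial correction. This device comes from \cite{RS,J}, and a virial weight with logarithmic gains was used for \eqref{SM} in \cite{JXYZ}.

In Section 4 we prove space-time bounds for $q$ that hold however the scale moves. Bounds of this kind were proved in the 2-equivariant class in \cite{BPT}. Ours rest on Soffer's observable \cite{So}, the hyperbolic tangent of the generator of dilations. Theorem \ref{T2} then follows from Hardy's inequality.

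\section{Approximate solutions}
\subsection{Preliminaries}
We write $\|\cdot\|$ and $\|\cdot\|_4$ for the norms of $L^2(rdr)$ and $L^4(rdr)$. Integrals with no indicated measure are taken with respect to $rdr$. We fix $0\le\vartheta\in C_c^\infty(1,2)$ with $\int\vartheta(y)dy=1$. By Hardy's inequality,
$$\cA g=r^{-2}\int_0^r|g|\,r'dr'\qquad\text{and}\qquad g\mapsto\int_r^\infty|g|\,\frac{dr'}{r'}$$
are bounded on $L^2(rdr)$ and $L^4(rdr)$. Finally, $\delta_0$ is a small absolute constant.

\medskip\noindent\emph{The gauge.} Let $v(\infty)=k$. Let ${\bf e}(r)\in T_{v(r)}S^2$ be the parallel unit field with ${\bf e}(\infty)=(-1,0,0)$. We identify $a_1{\bf e}+a_2v\times{\bf e}$ with $a_1+ia_2$ and set
$$p=k-v_3v,\qquad q=v_r-\frac pr,\qquad\omega=\frac p{1+v_3}\in\C\cup\{\infty\}.$$
Then $p=2\omega/(1+|\omega|^2)$ and $v_3=(1-|\omega|^2)/(1+|\omega|^2)$. On $\Sigma$ one has $E(u)=4\pi+\pi\|q\|^2$. From $p_r=-v_3(q+p/r)$ and $\partial_rv_3=\re((q+p/r)\bar p)$ we get
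\begin{equation}\label{ric}
(r\omega)_r=-\frac r2(q+\omega^2\bar q),\qquad\Big(\frac1{r\omega}\Big)_r=\frac1{2r}(\bar q+\omega^{-2}q).
\end{equation}
If $v\ne-k$ on $[r,\infty)$, these quantities are related to $w=(v_1+iv_2)/(1+v_3)$ by
\begin{equation}\label{hol}
\omega=e^{i\gamma}w,\qquad q=-2e^{i\gamma}\frac{w_r+w/r}{1+|w|^2},\qquad
\gamma=\int_r^\infty\frac{2\im(\bar ww_r)}{1+|w|^2}dr'=-\int_r^\infty\im(\bar\omega q)\,dr'.
\end{equation}

The tension field is $\tau=q_r+(1-v_3)q/r$, and \eqref{SM} reads $v_t=i\tau$. For any time dependent map, let $iA$ be the covariant time derivative of $\bf e$. Then
\begin{equation}\label{comp}
\begin{gathered}
(\partial_t+iA)(q+p/r)=\partial_rv_t,\qquad A_r=\im\big((q+p/r)\bar v_t\big),\\
(\partial_t+iA)p=-v_3v_t,\qquad(\partial_t+iA)\omega=-\tfrac12(v_t+\omega^2\bar v_t).
\end{gathered}
\end{equation}
Put $G=\frac12|q|^2+\re(p\bar q)/r$. One checks that $\re((q+p/r)\bar\tau)=G_r+2G/r$, and that
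$$\tau_r+\frac{v_3}r\tau=\Delta q-\frac{2(1-v_3)}{r^2}q-\frac{\re(p\bar q)}rq .$$
Define
\begin{equation}\label{W}
W=\frac{2(1-v_3)}{r^2}-\frac12|q|^2+2\int_r^\infty G\,\frac{dr'}{r'}.
\end{equation}
If $v_t=i\tau+\iota$ with an error $\iota$, it follows that
\begin{equation}\label{qeq}
(i\partial_t+\Delta-W)q=i\Big(\partial_r+\frac{v_3}r\Big)\iota-q\int_r^\infty\im\big((q+p/r')\bar\iota\big)dr'.
\end{equation}
For exact solutions the right side vanishes, and $A=-G+2\int_r^\infty G\,dr'/r'$. We also record
\begin{equation}\label{Wr}
r\partial_r\big(W+\tfrac12|q|^2\big)=-\frac{2(1-v_3)(3+v_3)}{r^2}-\frac{4\re(p\bar q)}r-|q|^2 .
\end{equation}

Harmonic maps correspond to $q=0$ and $\omega=z/r$ with $z\in\C\setminus\{0\}$. With $\ell=|z|$, their potential $W$ is
$$V=V_\ell=\frac{4\ell^2}{r^2(r^2+\ell^2)}=\frac4{r^2}-\frac4{r^2+\ell^2}.$$
The regular zero mode of $\Delta-V$ is $\varphi(r/\ell)$, where $\varphi(r)=(1+r^{-2})\ln(1+r^2)-1$.

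\begin{lemma}\label{static}
Let $\|q\|\le\delta_0$ and $\frac12\le|\omega(r_*)|\le2$. Let $z\in\C$ satisfy $d:=|z-r_*\omega(r_*)|\le r_*/4$. Set $\ell=|z|$, $h=\ell/(r^2+\ell^2)$, $N=W-V_\ell$,
$$T=\frac d{r^2+r_*^2}+\begin{cases}r^{-2}\int_{r_*}^r|q|\,r'dr',&r\ge r_*,\\ \int_r^{r_*}|q|\,dr'/r',&r\le r_*,\end{cases}$$
and $B=(h+T+|q|)(T+|q|)$. Then $|\omega|\le3$ and $|\omega-z/r|\les rT$ for $r\ge r_*$, while $|\omega^{-1}|\le3$ and $|\omega^{-1}-r/z|\les rT$ for $r\le r_*$. Moreover
\begin{gather*}
\Big|\frac pr-\frac{2z}{r^2+\ell^2}\Big|\les T,\qquad|G|\les(h+T+|q|)|q|,\\
|N|\les B+\int_r^\infty|G|\frac{dr'}{r'},\qquad r\big|\partial_r(N+\tfrac12|q|^2)\big|\les B.
\end{gather*}
\end{lemma}
\begin{proof}
Integrate \eqref{ric} from $r_*$. By the Cauchy--Schwarz inequality, the integral term in $T$ is $O(\delta_0/r)$. A continuity argument then gives the bounds on $\omega^{\pm1}$. They imply the bounds on $p$ and $G$, and also
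$$\Big|v_3-\frac{r^2-\ell^2}{r^2+\ell^2}\Big|\les r^2(h+T)T.$$
It remains to subtract from \eqref{W} and \eqref{Wr} the same identities for the harmonic map.
\end{proof}

\noindent\emph{Local theory.} We use the local well-posedness theorem of \cite{GKT} and its corollary; see also \cite{Sh}. If $u_0\in\Sigma$ and $\|q\|\le\delta_0$, there is a unique solution, continuous in $\Sigma$, for $|t|\le c\,s(u_0)^2$. It conserves the energy, depends continuously on $u_0$, and is continuous in $\dot H^2$ if $u_0\in\dot H^2$. Blow up in finite time occurs if and only if $\liminf s(u(t))=0$.

We call a solution \emph{smooth} if $\nabla u$ is continuous in every $H^j$. In that case $e^{2i\theta}q$ is smooth on $\R^2$ and belongs to $C_tH^2\cap C^1_tL^2$.

\begin{lemma}\label{smooth}
The solution with smooth data $u_0\in\Sigma$, $\|q\|\le\delta_0$, is smooth throughout its lifespan.
\end{lemma}
\begin{proof}
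A smooth solution continues as long as $\|\nabla u\|_{H^2}$ is bounded \cite{SSB,DW,McG}. Let $\bf D$ be the covariant derivative. The field ${\bf D}^2\nabla u$ solves a covariant Schr\"odinger equation with source $O(|\nabla u|^2|{\bf D}^2\nabla u|+|\nabla u||{\bf D}\nabla u|^2)$, and $\|{\bf D}\nabla u\|_{L^4}^2\les\|\nabla u\|_{L^\infty}\|{\bf D}^2\nabla u\|_{L^2}$. It is therefore enough to bound $\nabla u$ in $L^2_tL^\infty_x$.

On a compact part of the lifespan, $s(u)\sim1$ and $u$ is bounded in $\dot H^2$. Hence $\|q_r\|+\|q/r\|+\|q\|_{L^\infty}\les1$. By Lemma \ref{static}, the gradient of
$$(i\partial_t+\Delta)(e^{2i\theta}q)=(W-4r^{-2})e^{2i\theta}q$$
is $O\big((1+\ln_+^2\frac1r)(|q_r|+|q|/r)\big)$, which is bounded in $L^2+L^{4/3}$. Strichartz estimates give $q/r\in L^4_{t,x}$. Finally, $|\nabla u|\les1+\int_0^1|q|\,dr/r\les1+\|q/r\|_4$.
\end{proof}

\noindent\emph{Scales and norms.} Until the end of Section 3 we assume \eqref{crit} and \eqref{hyp}. We set
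$$b=\frac\mu{\sqrt t},\qquad\sigma=\frac\mu t,\qquad L=\ln\frac t{\mu^2},\qquad\rho=\frac r\mu,\qquad y=\frac r{\sqrt t}.$$
Thus $|Z'|\sim\sigma$ and $\sigma\mu=t\sigma^2=b^2$. Since $tb'/b$ is bounded and $\int_0b^2dt/t<\infty$, we have $b\to0$. The letter $\eta$ denotes small positive exponents that may change from line to line. In particular $b^\eta$ absorbs powers of $L=2|\ln b|$.

Fix $r_0$ small. On $(0,4r_0^2]$ the functions $t^{11/20}\sigma$ and $t^{11/20}\sigma L$ increase, and $t^{-C}\sigma L$ decreases. Put $m(r)=(\sigma L)(r^2)$ for $r\le2r_0$, and $m(r)=0$ otherwise. By \eqref{crit}, $\|m\|$ is finite and tends to $0$ with $r_0$. We have $rm\le1$, and $rm\le bLy^C$ for $y\ge1$. Consequently
\begin{equation}\label{m}
m\les b^\eta t^{-1/2}y^{-9/10}\qquad(y\ge1).
\end{equation}
The gauge quantities of $u^*$ are denoted by $q^*,\omega^*,\gamma^*$, and $\gamma_*=\gamma^*(0)$. Since $\|q^*\|\les\|m\|$, we may assume that $\|q^*\|$ is as small as we wish.

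For $\ell\in[\mu/2,2\mu]$ define
$$D=\partial_r-\frac{ir}{2t},\qquad|g|_*^2=|Dg|^2+V_\ell|g|^2,\qquad\|g\|_*^2=\int|g|_*^2 .$$
Since $|\partial_r|g||\le|Dg|$ and $V^{1/2}\sim r^{-1}\jb\rho^{-1}$, the Cauchy--Schwarz and Hardy inequalities in the variable $\ln\rho$ give
\begin{equation}\label{hardy}
\sup_r\frac{|g|}{\ln^{1/2}(2+\rho)}+\Big\|\frac g{r\ln(2+\rho)}\Big\|\les\|g\|_* .
\end{equation}
The rest of this section proves the following statement.

\begin{proposition}\label{app}
For small $t$ there is a smooth equivariant map $\tilde u(t)$, and for $\ell\in[\mu/2,2\mu]$ there are a number $c(t,\ell)\in\C$ and a function $g_a(r,t,\ell)$, with the properties below. We write $f,\tilde\omega,\tilde W$ for the quantities $q,\omega,W$ of $\tilde u$, and $\cR=(i\partial_t+\Delta-\tilde W)f$.

\noindent(i) $\tilde u=k$ outside $\sqrt t\le r\le2r_0$, and
$$|f|+r|f_r|+|\tilde\omega|/r\les m,\qquad|\cR|\les t^{-1}\sigma L\,y^{-20}1_{y\ge1}.$$
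As $t\to0$, $(f,\tilde\omega/r)\to(q^*,\omega^*/r)$ pointwise and in $L^2$.

\noindent(ii) Uniformly in $\ell$, one has $c=ie^{i\gamma_*}Z'(1+o(1))$ and
\begin{gather}
\big|(r\partial_r)^j\big(g_a-c\varphi(r/\ell)\big)\big|\les\sigma y^2\ln(2+\rho)1_{\rho\ge1}\qquad(y\le1,\ j=0,1),\label{ga}\\
\|g_a\|_*+\|\ell\partial_\ell g_a\|_*\les\sigma L,\qquad\|\jb y^{-1/4}g_a\|\les bL,\qquad\|g_a\|=o(1).\label{ga2}
\end{gather}

\noindent(iii) If $\ell=\ell(t)$ and $|\ell'|\les\sigma$, then $F_a=(i\partial_t+\Delta-V_\ell)g_a+\cR$ satisfies
$$|F_a|_*\le F_1+F_2,\qquad\|\jb\rho^{1/2}F_1\|\les\frac\sigma t,\qquad\|F_2\|\les\frac\sigma{t\sqrt L}.$$
\end{proposition}

\subsection{Remote region $r\gtrsim\sqrt t$}
In the coordinate $w$, equation \eqref{SM} is
\begin{equation}\label{ster}
iw_t=-\Delta w+r^{-2}w+\frac{2\bar w}{1+|w|^2}\big(w_r^2-r^{-2}w^2\big).
\end{equation}
All bounds in this subsection remain true after applying any power of $r\partial_r$. By \eqref{hyp}, $w^*=O(rm)$. Let $\sum t^nw_n(r)$ be the formal solution of \eqref{ster} with $w_0=w^*$. Since $rm\le1$, induction gives $w_n=O(r^{1-2n}m)$. We define $\tilde u$ by its coordinate
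$$\tilde w=(1-\chi(y))\sum_{n=0}^Jt^nw_n .$$
It solves \eqref{ster} up to an error $O(r^{-1}my^{-2J})$ supported in $y\ge1$. For $y\ge2$ this follows from Taylor's formula in $t$, and for $1\le y\le2$ every term has this size.

By \eqref{hol} and \eqref{qeq}, $f=O(m)$, $\tilde\omega=O(rm)$ and $\cR=O(r^{-2}my^{-2J})$. We fix $J$ so large that $\cR=O(t^{-1}\sigma Ly^{-20})$. The limits in part (i) follow by dominated convergence.

\subsection{Self-similar region $r\sim\sqrt t$}
Let $\cI H(t)=i\int_0^te^{i(t-t')\Delta}H(t')dt'$, so that $(i\partial_t+\Delta)\cI H=-H$.

\begin{lemma}\label{duh}
Let $\kappa=\sigma$ or $\kappa=\sigma L$, and let $H(r,t)=t^{-1}\kappa(t)H_0(y,t)$. Suppose that $\jb y^{j+2}H_0(\cdot,t)$ is bounded in $H^{j+2}(\R^2)$. Then $X=\cI H$, as a function of $y$, is $O(\kappa)$ in $C^j(\{|y|\le3\})$, and
$$\|DX\|\les\kappa,\qquad\|\jb y^{-1/4}X\|\les\sqrt t\,\kappa,\qquad\|X\|^2\les\int_0^t\kappa^2dt'.$$
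\end{lemma}
\begin{proof}
By scaling,
$$X(\sqrt t\,\cdot,t)=i\int_0^1\kappa(t\lambda)\,e^{i(1-\lambda)\Delta}\big[\lambda^{-1}H_0(\cdot/\sqrt\lambda,t\lambda)\big]d\lambda,\qquad\kappa(t\lambda)\le\lambda^{-11/20}\kappa(t).$$
For $\lambda\ge\frac12$ we use the Sobolev embedding. For $\lambda\le\frac12$, the bracket has bounded $L^1$ moments up to order $j$, so differentiating the kernel gives the $C^j$ bound. Its $L^{5/3}$ norm is $O(\lambda^{-2/5})$. The dispersive estimate therefore bounds $X(\sqrt t\,\cdot,t)$ by $C\kappa$ in $L^{5/2}$. As $\jb y^{-1/4}\in L^{10}(\R^2)$, the weighted estimate follows.

The operator $x+2it\nabla$ commutes with the free equation. Hence $t\|DX\|\les\int_0^t\kappa\,dt'\les t\kappa$. Finally, $\|H\|\les t^{-1/2}\kappa$ and $\|H\|_{L^1}\les\kappa$, so
$$\big|\big(e^{-it'\Delta}H(t'),e^{-it''\Delta}H(t'')\big)\big|\les\frac{\kappa(t')\kappa(t'')}{t'+t''}.$$
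Hilbert's inequality gives the last estimate.
\end{proof}

Set $X_1=\cI\cR$ and apply the lemma with $j=8$. Since $X_1$ is a free solution for $y<1$, we get $|(t\partial_t)^jX_1(0,t)|\les\sigma L$ for $j\le4$.

\begin{lemma}\label{trace}
As $t\to0$, $X_1(0,t)=ie^{i\gamma_*}Z'(t)L(t)(1+o(1))$.
\end{lemma}
\begin{proof}
It suffices to consider sequences $t_j\to0$ with $\beta(t_j)\to\beta_0$. By \eqref{hyp}, $w^*(\sqrt{t_j}\,r)/w^*(\sqrt{t_j})\to r^{2\beta_0-1}$ in $C^\infty_{loc}(0,\infty)$. Also $w^*(\sqrt{t_j})\to0$, so the nonlinear terms disappear under this rescaling, while the phase in \eqref{hol} tends to $\gamma_*$. Therefore $e^{-i\gamma_*}\sqrt{t_j}f(\sqrt{t_j}\,r,t_jt)/w^*(\sqrt{t_j})$ converges to
$$f_\infty=-2\Big(\partial_r+\frac1r\Big)\Big[(1-\chi(y))\sum_{n\le J}\frac{(it)^n}{n!}(\Delta-r^{-2})^nr^{2\beta_0-1}\Big].$$
The rescaled errors converge to $\cR_\infty=(i\partial_t+\Delta)f_\infty$. For $t\le1$ they and their $r\partial_r$ derivatives are uniformly $O(t^{-31/20}y^{-20}1_{y\ge1})$. We may thus pass to the limit in the integral from the proof of Lemma \ref{duh}.

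Now $f_\infty+\cI\cR_\infty$ is the tempered solution of the free equation with initial value $-4\beta_0r^{2\beta_0-2}$, and $f_\infty$ vanishes near $r=0$. For $\re a>0$ one has $(e^{a\Delta}r^{2\beta_0-2})(0)=(4a)^{\beta_0-1}\Gamma(\beta_0)$. Letting $a\to i$ gives $\cI\cR_\infty(0,1)=i\beta_0(4i)^{\beta_0}\Gamma(\beta_0)$. Multiply by $e^{i\gamma_*}w^*(\sqrt{t_j})/\sqrt{t_j}$ and use \eqref{rad}.
\end{proof}

We next add a wave with a logarithmic singularity. Let $c_0=X_1(0,t)/L$ and $d_0=0$. For $n=1,2,3$ define $c_n,d_n$ by
$$4n^2c_n=-ic_{n-1}',\qquad4n^2d_n+8nc_n=-i(d_{n-1}'-c_{n-1}/t).$$
Then $c_n,d_n=O(\sigma t^{-n})$. Put
$$\Psi=\chi(y)\sum_{n=0}^3r^{2n}(c_n\ln y^2+d_n).$$
Let $H$ be the function $(i\partial_t+\Delta)\Psi$, computed for $r>0$. It is supported in $y\le2$, and for $y\le1$ it equals $ir^6(c_3'\ln y^2+d_3'-c_3/t)$. So Lemma \ref{duh} applies to $X_2=\cI H$ with $\kappa=\sigma$ and $j=4$. In particular $|X_2(0,t)|+t|\partial_tX_2(0,t)|\les\sigma$. The function $\Phi=X_1+\Psi+X_2$ satisfies $(i\partial_t+\Delta)\Phi=-\cR$ for $r>0$.

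Write $X_1+X_2=a_0+a_1r^2+O(\sigma Ly^4)$ for $y\le1$. The equation at $r=0$ gives $4a_1=-ia_0'$. Set
$$\Phi_1=c_0\ln y^2+a_0=c_0\ln\rho^2+X_2(0,t),\qquad\Phi_2=\Phi-\chi(y)\Phi_1 .$$
For $\mu\le r\le\sqrt t$ we have $|\partial_t\Phi_1|\les t^{-1}\sigma\ln(2+\rho)$ and $y^2L\les\ln(2+\rho)$. The relations for $c_1,d_1,a_1$ give
$$\Phi_2=-\tfrac14r^2(i\partial_t\Phi_1+8c_1)+O(\sigma Ly^4)$$
there, and $r\partial_r$ may be applied twice to this expansion. Hence
\begin{equation}\label{Phi2}
|(r\partial_r)^j\Phi_2|\les\sigma y^2\ln(2+\rho),\qquad\mu\le r\le\sqrt t,\quad j\le2 .
\end{equation}

\subsection{Inner region $r\les\sqrt t$}
We replace $\Phi_1$ by a multiple of the zero mode:
$$g_a=\chi(y)\,c\,\varphi(r/\ell)+(1-\chi(\rho))\Phi_2,\qquad c=\frac{a_0}{\ln(t/\ell^2)-1}.$$
Then
\begin{equation}\label{cc}
c-c_0=\frac{X_2(0,t)+c_0\big(1+\ln(\ell^2/\mu^2)\big)}{\ln(t/\ell^2)-1}=O(\sigma/L).
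\end{equation}
If $|\ell'|\les\sigma$, the same formula gives $t(c-c_0)'=O(\sigma/L)$. Since $g_a=X_1+X_2$ for $y\ge2$, part (ii) of Proposition \ref{app} follows from \eqref{Phi2}, \eqref{cc} and Lemmas \ref{duh} and \ref{trace}. Here $\|g_a\|=o(1)$ uses \eqref{crit}.

We turn to part (iii). For $\rho\ge2$ we have $g_a=\Phi+\chi(y)\Theta$, where by the choice of $c$
$$\Theta=c\varphi(r/\ell)-\Phi_1=c\varphi_1(r/\ell)+(c-c_0)\ln y^2 .$$
Here $\varphi_1(r)=\varphi(r)-\ln r^2+1$ is $O(r^{-2}\ln(2+r))$ for $r\ge1$, as are its $r\partial_r$ derivatives. Using $(\Delta-V)\varphi(r/\ell)=0$, we find
$$F_a=\begin{cases}
i\partial_t\big(c\varphi(r/\ell)\big)+(i\partial_t+\Delta-V)\big((1-\chi(\rho))\Phi_2\big),&\rho\le2,\\
i\partial_t\big(c\varphi_1(r/\ell)\big)-V\Phi_2+i\partial_t\big((c-c_0)\ln y^2\big),&\rho\ge2,\ y\le1,\\
(i\partial_t+\Delta)\big(\chi(y)\Theta\big)-Vg_a,&y\ge1 .
\end{cases}$$

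In the first line, use \eqref{Phi2} and $(i\partial_t+\Delta)\Phi_2=-i\partial_t\Phi_1$. They give $|F_a|+r|\partial_rF_a|\les\sigma\rho^2/t$. The first two terms of the second line, and their $r\partial_r$ derivatives, are $O(t^{-1}\sigma\rho^{-2}\ln\rho)$. All these terms go into $F_1$.

The last term of the second line is $O\big(\sigma(1+|\ln y|)/(tL)\big)$. Its product with $V^{1/2}$ is $O(\sigma/(tr\rho))$ and goes into $F_1$. Its $D$ derivative is $O(\sigma/(tLr))$. This has norm $O(\sigma/(t\sqrt L))$ on $\mu\le r\le\sqrt t$ and goes into $F_2$.

In the third line, the first term is supported in $1\le y\le2$ and has $*$-norm $O(\sigma/(tL))$. The second has $*$-norm $O(b^\eta\sigma/t)$ on $y\ge1$, by \eqref{hardy}, \eqref{ga2} and $V\les b^2t^{-1}y^{-4}$. Proposition \ref{app} is proved.\qed

\section{Proof of Theorem \ref{T1}}
\subsection{Main proposition}
Let $t_1>0$ be small. With all quantities evaluated at $t=t_1$ and $\ell=\mu$, choose $q_1\in C_c^\infty(0,\infty)$ such that
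$$\|q_1-f-g_a\|\le b^2,\qquad\|q_1-f-g_a\|_*\le b^2\sigma.$$
Then $\|q_1\|\to\|q^*\|$ as $t_1\to0$. Solve the system $v_r=q_1+(k-v_3v)/r$, ${\bf e}_r=-(v_r\cdot{\bf e})v$, starting at $r=\mu$ with $\omega(\mu)=e^{i(\gamma_*+\alpha)}$. A horizontal rotation, which changes neither $q$ nor $\omega$, normalizes ${\bf e}(\infty)$. The resulting map belongs to $\Sigma$ by Lemma \ref{static}. It is smooth, because it is harmonic near $0$ and near $\infty$.

Let $u$ be the solution with these data at time $t_1$. It is smooth by Lemma \ref{smooth}. Since $W$ is real, the usual virial argument shows that $rq$ is continuous in $L^2$. Define
$$z(t)=\int(r\omega)(\mu\rho,t)\,\vartheta(\rho)\,d\rho,\qquad\ell=|z|,\qquad g=q-f,\qquad\eps=g-g_a(\cdot,t,\ell(t)).$$

\begin{proposition}\label{main}
There is $t_0>0$ such that, for all $t_1\in(0,t_0)$, the solution $u$ exists on $[t_1,t_0]$ and satisfies
\begin{equation}\label{boot}
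\|\eps\|_*\le\sigma,\qquad|\omega(\mu,t)-e^{i(\gamma_*+\alpha)}|\le\tfrac14,\qquad\|\jb y^{-1/4}g\|\le bL^2 .
\end{equation}
Moreover $\omega(\mu,t)-e^{i(\gamma_*+\alpha)}\to0$ as $t\to0$, uniformly in $t_1\le t$.
\end{proposition}

At $t=t_1$, \eqref{ric} gives $z=e^{i\gamma_*}Z+O(b^2\mu)$. By \eqref{ga2}, $\|\eps\|_*\les b^\eta\sigma$ and $\|\jb y^{-1/4}g\|\les bL$ at that time. We assume \eqref{boot} on an interval starting at $t_1$ and improve it. By Lemma \ref{static}, the second bound in \eqref{boot} implies $\ell\in[\mu/2,2\mu]$ and $s(u)\sim\mu$. So the solution continues as long as \eqref{boot} holds. No constant below depends on $t_1$.

The equations for $g$ and $\eps$ are
\begin{align}
(i\partial_t+\Delta-W)g&=(W-\tilde W)f-\cR,\label{geq}\\
(i\partial_t+\Delta-V)\eps&=F:=Ng+(W-\tilde W)f-F_a,\qquad N=W-V_\ell.\label{eeq}
\end{align}

\subsubsection{The nonlinear terms}
We have $\|g\|_*\les\sigma L$. By \eqref{hardy} and \eqref{ga}, $|q|=|g|\les\sigma\ln(2+\rho)$ for $y\le1$. On a dyadic annulus $\Omega$ of radius $r$,
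$$\sup_\Omega|g|^2\les r^{-2}\|g\|_{L^2(\Omega)}^2+r^{-1}\|g\|_{L^2(\Omega)}\|Dg\|.$$
Together with \eqref{boot}, this gives
\begin{equation}\label{gpt}
|g|\les\sigma L^2\jb y^{-3/8},\qquad\|g\|_4^2\le\|\jb y^{1/4}g\|_{L^\infty}\|\jb y^{-1/4}g\|\les b^\eta\sigma .
\end{equation}
Subtracting the equations \eqref{ric} for $u$ and $\tilde u$, we get
$$\big(r(\omega-\tilde\omega)\big)_r=-\frac r2\big(g+\omega^2\bar g+(\omega+\tilde\omega)(\omega-\tilde\omega)\bar f\,\big).$$
For $r\ge\mu$ we have $|\omega|\le3$, and $\int_\mu^\infty|\omega+\tilde\omega||f|dr\les(\|p/r\|+\|m\|)\|m\|\les1$. By Gronwall's lemma,
\begin{equation}\label{om}
|\omega-\tilde\omega|/r\les\mu r^{-2}+\cA g\qquad(r\ge\mu).
\end{equation}

\emph{The region $y\ge1$.} Set $U=|g|+\cA g+\mu r^{-2}$ and $B_1=(m+U)U$. By \eqref{m} and \eqref{gpt},
$$U\les\sigma L^2y^{-3/8},\qquad|q|+\frac{|\omega|}r\les m+U\les b^\eta t^{-1/2}y^{-3/8},\qquad\|B_1\|_{L^2(y\ge1)}\les b^\eta\sigma.$$
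The function $G$, the local terms of \eqref{W}, and the right side of \eqref{Wr} are quadratic forms in $(q,\omega/r)$ whose coefficients are smooth in $\omega$. Since $rm\le1$, we deduce
\begin{gather}
|G|+|N|+r\big|\partial_r(N+\tfrac12|q|^2)\big|\les b^\eta t^{-1}y^{-3/4},\label{Nout}\\
|W-\tilde W|\les B_1+\int_r^\infty B_1\frac{dr'}{r'},\qquad r\big|\partial_r(W-\tilde W+\tfrac12|q|^2-\tfrac12|f|^2)\big|\les B_1.\notag
\end{gather}
In particular
\begin{equation}\label{dW}
\|W-\tilde W\|_{L^2(y\ge1)}\les b^\eta\sigma .
\end{equation}
Now use $\partial_r|q|^2=2\re(\bar qDq)$, the bound $|\partial_r(|q|^2-|f|^2)|\les|g||Df|+|q||Dg|$, and $|Df|+|f|/r\les1/t$. We obtain
$$|Ng|_*+|(W-\tilde W)f|_*\les\frac1t\Big(|W-\tilde W|+B_1+b^\eta|Dg|+b^\eta y^{-3/4}\frac{|g|}r\Big).$$
The right side is $O(b^\eta\sigma/t)$ in $L^2(y\ge1)$.

\emph{The region $y\le1$.} Here $f=0$ and $g=q$. Let
$$Y^2=\mu\int_0^\mu|\eps|^2r^{-2}dr,\qquad\text{so that}\quad\int_0^\mu|\eps|\frac{dr}r\le Y.$$
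Apply Lemma \ref{static} with $r_*=\mu$. By \eqref{ric}, $d\les\sigma\mu^2$. Hence $T+|q|\les\sigma\ln(2+\rho)+Y1_{\rho\le1}$, and $\int_0^\mu|G|\,dr/r\les(\mu^{-1}+Y)(\sigma+Y)$. Using \eqref{Nout} for the rest of the integral of $G$, we get
$$|Nq|_*\les\Big[\frac{\ln(2+\rho)}{t\jb\rho^2}+\Big(\frac Y\mu+Y^2\Big)1_{\rho\le1}+\frac{b^\eta}t\Big]\Big(|Dq|+\frac{|q|}r\Big).$$
For every $\rho_1$, the last factor has norm $O(\sigma\ln^{3/2}(2+\rho_1))$ on $\{\rho\le\rho_1,\ y\le1\}$. We sum over dyadic values of $\rho_1$ and add the contribution of $F_a$. Provided $|\ell'|\les\sigma$, which is checked next, this gives
\begin{equation}\label{F}
|F|_*\le F_1+F_2,\qquad\|\jb\rho^{1/2}F_1\|\les\frac{\sigma+Y}t+\sigma Y^2,\qquad\|F_2\|\les\frac\sigma{t\sqrt L},
\end{equation}
with new functions $F_1,F_2$.

\subsubsection{Control of the parameters}
For $1\le\rho\le2$ we have $(r\omega)_r=O(\mu\sigma)$ and $r\omega=z+O(b^2\mu)$. So \eqref{comp} gives
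\begin{equation}\label{z1}
z'=\int\Big(-iAr\omega-\frac{ir}2(\tau-\omega^2\bar\tau)\Big)\vartheta(\rho)\,d\rho+O(b^2\sigma).
\end{equation}
Substitute $q=c\varphi(r/\ell)$ and $\omega=z/r$ in the formulas for $\tau,G,A$, and keep the terms linear in $c$. Since
$$2\int_r^\infty\frac{\varphi(r')}{1+r'^2}\frac{dr'}{r'}=\frac{\ln(1+r^2)}{r^2},$$
the result is
$$\tau_a=\frac{2cr}{r^2+\ell^2},\qquad G_a=\frac{2\re(z\bar c)\varphi(r/\ell)}{r^2+\ell^2},\qquad A_a=\frac{2\re(z\bar c)}{r^2+\ell^2}.$$
With these values the bracket in \eqref{z1} equals $-ic$ for every $r$.

For $\mu\le r\le\sqrt t$, Lemma \ref{static} and \eqref{ga} give $|G-G_a|\les h|\eps|+b^\eta/t$. For $y\ge1$, both $G$ and $G_a$ obey the bound \eqref{Nout}. Hence, for $1\le\rho\le2$,
$$\mu|A-A_a|\les\|\eps\|_*+b^\eta\sigma,\qquad r|\tau-\tau_a|\les r|\eps_r|+|\eps|+b^2\sigma.$$
We conclude that
\begin{equation}\label{mod}
z'=-ic+O(\|\eps\|_*+b^\eta\sigma)=e^{i\gamma_*}Z'+O(\|\eps\|_*)+o(\sigma).
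\end{equation}
In particular $|\ell'|\les\sigma$, and \eqref{F} holds.

\subsubsection{Control of the weighted $L^2$ norm}
Let $\varpi(y)=\jb y^{-1/2}$ and $\cN=\int\varpi|g|^2$. Since $W$ is real, \eqref{geq} yields
$$t\cN'=\frac12\int y\varpi'|g|^2+2\sqrt t\int\varpi'\im(\bar gDg)+2t\im\int\varpi\bar g\big((W-\tilde W)f-\cR\big).$$
Here $y\varpi'=-\frac12\varpi+\frac12\jb y^{-5/2}$, and $|g|^2\les\sigma^2L^3\ln(2+y)$ by \eqref{hardy}. The last two terms are $O(bL\cN^{1/2})$, by \eqref{dW} and Proposition \ref{app}(i). Thus $t\cN'\le-\frac18\cN+Cb^2L^3$. For small $t$ the function $t^{1/9}b^2L^3$ increases. Integration gives
\begin{equation}\label{N}
\|\jb y^{-1/4}g\|\les bL^{3/2}.
\end{equation}

\subsubsection{Energy control}
The pseudo-conformal identity for \eqref{eeq} is
$$\frac d{dt}\big(t^2\|\eps\|_*^2\big)=t\int(2V+rV_r+tV_t)|\eps|^2+2t^2\im\int\big(DF\,\overline{D\eps}+VF\bar\eps\big).$$
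It is justified by regularizing the data and the source of this linear equation; note that $V-4r^{-2}$ is smooth and bounded. Since $|\ell'|\les\sigma$, we have $|2V+rV_r+tV_t|\les V$.

Let $K$ be large and put $\cL=\int_{\rho\le K}|\eps|_*^2$. Only the constants written $C_K$ may depend on $K$. By \eqref{hardy}, $\int_{\rho\ge K}V|\eps|^2\les\sigma^2/K$. So \eqref{F} gives
\begin{equation}\label{en}
\frac1t\frac d{dt}\big(t^2\|\eps\|_*^2\big)\les\cL+(\sigma+Y)\big(\cL^{1/2}+K^{-1/2}\sigma\big)+b^2Y^2+L^{-1/2}\sigma^2 .
\end{equation}

To control $\cL$ and $Y$, we introduce
$$\cM=\im\int a\,\bar\eps\eps_r,\qquad a=r\chi_K(\rho)+\kappa_1\mu\chi(\rho),\qquad\chi_K(\rho)=\chi\Big(\frac{\ln\ln(3+\rho)}K\Big),$$
where $\kappa_1>0$ is a small absolute constant. On the support of $a$, every function $\psi$ satisfies $|\psi|\le C_K\mu|\psi|_*$ and $|\psi_r-D\psi|\le C_Kb^2|\psi|_*$. Therefore $|\cM|\le C_K\mu^2\sigma^2$. The virial identity reads
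$$\cM'=\int\Big(2a_r|\eps_r|^2-\tfrac12\Delta\big(a_r+\tfrac ar\big)|\eps|^2-aV_r|\eps|^2\Big)+O\big(C_Kb^2(\sigma^2+Y^2)\big).$$
The error comes from $a_t=O(C_K\sigma)$ and from the source, which contributes $O(C_K\mu^2\sigma\|F\|_*)$. There is no boundary term, since $\eps=O(r^2)$ at the origin.

We have $-rV_r\ge2V$, and $|(\rho\partial_\rho)^j\chi_K|\les K^{-1}\ln^{-j}(2+\rho)$ for $j=1,2,3$. In particular
$$|\Delta(2\chi_K+\rho\chi_K')|\les K^{-1}r^{-2}\ln^{-2}(2+\rho).$$
By \eqref{hardy}, the part $r\chi_K$ of $a$ contributes at least $\cL-C\sigma^2/K-C_Kb^2\sigma^2$. For $r\le\mu$,
$$-\tfrac12\Delta r^{-1}-V_r\ge\big(\tfrac85-\tfrac12\big)r^{-3}.$$
So the part $\kappa_1\mu\chi$ contributes at least $\kappa_1Y^2-C\kappa_1\cL$. We fix $\kappa_1$ small. Then there is $t_K>0$ such that
\begin{equation}\label{vir}
\cM'\ge\tfrac12\kappa_1(\cL+Y^2)-C\sigma^2/K\qquad(t\le t_K).
\end{equation}

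\subsubsection{Proof of Proposition \ref{main}}
Combine \eqref{en} and \eqref{vir} using Young's inequality. For $K$ large, and after decreasing $t_K$,
$$\frac d{dt}\Big(t^2\|\eps\|_*^2-\sqrt K\,t\cM\Big)\les K^{-1/2}t\sigma^2\qquad(t\le t_K).$$
We have $\int_0^tt'\sigma^2dt'\les\mu^2$ and $t|\cM|\le C_Kb^2\mu^2$. Integrating from $t_1$, we get $\|\eps\|_*\les K^{-1/4}\sigma$ for $t\le t_K$. Since $\int_0^t\sigma\,dt'\les\mu$, \eqref{mod} then gives
$$|\omega(\mu,t)-e^{i(\gamma_*+\alpha)}|\les K^{-1/4}\qquad(t\le t_K).$$
For one large $K$ and a small $t_0\le t_K$, these bounds and \eqref{N} strictly improve \eqref{boot}. So \eqref{boot} holds on $[t_1,t_0]$. The last assertion follows because $K$ is arbitrary.\qed

\subsection{Proof of the theorem}
In Steps 1 and 2, limits are taken as $t\to0$, uniformly in $t_1\le t$.

\emph{Step 1: the radiation.} The function $g$ is bounded in $L^2$, and
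$$\|tg_r-\tfrac i2rg\|=t\|Dg\|\les\mu L\to0.$$
Hence $g\rightharpoonup0$ and $q\rightharpoonup q^*$. Since $\|q\|=\|q_1\|\to\|q^*\|$, we get $q\to q^*$ and $g\to0$ in $L^2$.

By \eqref{om}, $\omega\to\omega^*$ pointwise. The function $\mu r^{-2}1_{r\ge\mu}$ tends to zero weakly in $L^2$. So \eqref{om} and the last formula in \eqref{hol} show that $\gamma-\gamma^*\to0$ uniformly on $r\ge\mu$. Thus $u\to u^*$ pointwise away from the origin. By Proposition \ref{main}, also $e^{-i\alpha}w(\mu,t)\to1$.

\emph{Step 2: the decomposition.} For $y\le1$ we have $v_\rho=(k-v_3v)/\rho+O(b^2\ln(2+\rho))$. By Step 1, it follows that $e^{-\alpha R}u(\mu\,\cdot,t)\to\phi$ pointwise. Both pointwise limits are also weak limits in $\dot H^1$. By \eqref{bog},
$$E(u)\to4\pi+\pi\|q^*\|^2=E(\phi)+E(u^*).$$
Expanding the square, we obtain
\begin{equation}\label{dec}
\big\|u(t)-e^{\alpha R}\phi(\cdot/\mu)-(u^*-k)\big\|_{\dot H^1}\to0 .
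\end{equation}

\emph{Step 3: compactness.} Since $\|Dq\|\les1/t$, the functions $q(t_0)$ are bounded in $H^1_{loc}$ as $t_1\to0$. For $M>0$,
$$\frac d{dt}\int\chi\Big(\frac r{Mt}\Big)|q|^2=\frac2{Mt}\int\chi'\Big(\frac r{Mt}\Big)\im(\bar qDq)=O\Big(\frac1{Mt^2}\Big).$$
Given $\epsilon>0$, Step 1 provides $t'$ such that $\|q(t')\|_{L^2(r\ge2r_0)}\le\epsilon$ for all $t_1\le t'$. Taking $M$ large, we get $\|q(t_0)\|_{L^2(r\ge2Mt_0)}\le2\epsilon$.

Hence, along a sequence $t_1\to0$, $q(t_0)$ converges in $L^2$, and $v(t_0)$ and ${\bf e}(t_0)$ converge locally uniformly on $(0,\infty)$. The limit map is in $\Sigma$ by Lemma \ref{static}. By \eqref{bog}, its energy is the limit of the energies. So $u(t_0)$ converges in $\dot H^1$.

Since $s(u(t))\sim\mu(t)$ uniformly, the local theory shows that the solutions converge, locally uniformly in time, to a solution in $C((0,t_0],\Sigma)$. This solution satisfies \eqref{dec} and has energy $4\pi+\pi\|q^*\|^2$. The smallness assertions follow by taking $r_0$, and then $t_0$, small.

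\emph{Step 4: regularity.} Suppose $\liminf\re\beta>1$, so that $\int_0^t\sigma L\,dt'/t'\les\sigma L$. Duhamel's formula gives $\|\nabla X_1\|+\|\nabla X_2\|\les\sigma L$. Hence $\|rg_a/t\|\les\sigma L$, and we may choose $q_1$ so that $g(t_1)$ obeys the same bound. By \eqref{geq} and \eqref{dW},
$$\frac d{dt}\Big\|\frac{rg}t\Big\|\les\frac1t\Big(\|Dg\|+\|r(W-\tilde W)f\|+\|r\cR\|\Big)\les\frac{\sigma L}t .$$
So $q_r(t_0)$ and $q(t_0)/r$ are bounded in $L^2$, uniformly in $t_1$. Since $|\Delta u|^2=|\tau|^2+|\nabla u|^4$, Lemma \ref{static} shows that $u(t_0)$ is bounded in $\dot H^2$. The limit solution is then continuous in $\dot H^2$ by the local theory.\qed

\section{Proof of Theorem \ref{T2}}
In Sections 4.1 and 4.2, $u$ is a smooth solution in $\Sigma$ on a compact interval $I\subset(0,\infty)$, with $\|q\|\le\delta\le\delta_0$. We apply Lemma \ref{static} with $r_*=\ell=s(u(t))$ and $z=\ell\omega(\ell)$, so that $d=0$. The function $\ell(t)$ is measurable, and we never differentiate it.

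\subsection{Space-time estimates}
Let $\xi=\ln r$ and $P=-i\partial_\xi$, and let $|\cdot|_2$ be the norm of $L^2(d\xi)$. Set
$$n_0(t)=|\jb P^{-1}Pq|_2+\|V^{1/2}q\|,\qquad n(t)=n_0(t)+\|q\|_4^2 .$$
The function $h$ is decreasing in $r$, and $h\les V^{1/2}$. Hardy's inequalities therefore give $\|hT\|\les\|V^{1/2}q\|$ and $\|T\|_4\les\|q\|_4$. Thus
\begin{equation}\label{n}
\|B\|+\|N\|+\|A\|\les n .
\end{equation}

\begin{proposition}\label{st}
One has $\int_In^2dt\les\delta^2$, with a constant independent of $I$.
\end{proposition}
\begin{proof}
Let $X=\|n_0\|_{L^2(I)}+\|q\|_{L^4(I\times\R^2)}$. By \eqref{n}, $\|N\|_{L^2_{t,x}}\les X+X^2$.

\emph{Step 1: local decay.} Let $\psi=rq$, so that $|\psi|_2=\|q\|$ and $i\psi_t=r^{-1}P^2q+(V+N)\psi$. For $a\in\R$ put
$$T_a=\tanh\frac{P-a}2,\qquad\psi_a=\sech\Big(\frac{P-a}2\Big)\psi.$$
We claim that
\begin{equation}\label{tanh}
\begin{split}
\frac d{dt}\int\bar\psi\,T_a\psi\,d\xi={}&2\int\frac{\lambda^2\sin1}{\cosh(\lambda-a)+\cos1}|\hat q(\lambda)|^2d\lambda+\int\im V(e^{-i/2}r)\,|\psi_a|^2d\xi\\
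&+2\im\int N\psi\,\overline{T_a\psi}\,d\xi,
\end{split}
\end{equation}
where $\hat q$ is the unitary Fourier transform in $\xi$. The left side equals $2\im\int i\psi_t\overline{T_a\psi}\,d\xi$. The first term on the right comes from $r^{-1}T_ar=\tanh\frac{P-i-a}2$. For the second, write
$$\psi=\tfrac12(\psi_++\psi_-),\qquad T_a\psi=\tfrac12(\psi_+-\psi_-),\qquad\psi_\pm(\xi)=e^{\mp a/2}\psi_a(\xi\mp\tfrac i2).$$
Then
$$2\im\int V\psi\,\overline{T_a\psi}\,d\xi=\im\int V(e^\xi)\,\psi_a(\xi+\tfrac i2)\,\overline{\psi_a(\xi-\tfrac i2)}\,d\xi.$$
Shifting the contour by $-i/2$ proves \eqref{tanh}. The shift is legitimate because, in the strip $|\im\xi|<\frac12$, $r^2V$ is bounded and holomorphic and $r^{-1}\psi_a$ belongs to the Hardy space.

The argument of $V(e^{-i/2}r)$ lies in $[1,2]$, and its modulus is at least $V(r)$. So $\im V(e^{-i/2}r)\ge V(r)\sin1$, whatever the value of $\ell$.

The kernel of $T_a$ is ${\rm p.v.}\,ie^{ia\xi}/\sinh\pi\xi$. Hence $r^{-1}T_ar$ is bounded on $L^4(rdr)$, uniformly in $a$. The time integral of the last term in \eqref{tanh} is therefore $O(X^3+X^4)$. It follows that the time integrals of the two positive terms are $O(\delta^2+X^3+X^4)$.

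Integrate the first of these bounds against $\jb a^{-2}da$. This controls $|\jb P^{-1}Pq|_2$ in $L^2_t$. The second bound, with $a=0$, controls $\|V^{1/2}Sq\|$ in $L^2_t$, where
$$S=\cos\tfrac12\,\sech\frac{P-i}2.$$
The symbol of $S$ equals $1$ at the origin. So $q^\sharp=q-Sq$ satisfies $|q^\sharp|_2\les|\jb P^{-1}Pq|_2$. Since $r^2V\le4$, we obtain
\begin{equation}\label{s1}
\|n_0\|_{L^2(I)}^2\les\delta^2+X^3+X^4 .
\end{equation}

\emph{Step 2: the $L^4$ norm.} The kernel of $S$ is $\cos\frac12\,e^{-\xi}\sech\pi\xi$, so $S$ is bounded on every $L^p(rdr)$. Moreover $\|\partial_rSq\|=|PSq|_2\les n_0$. The Gagliardo--Nirenberg inequality gives $\|Sq\|_4^4\les\delta^2n_0^2$.

With $\tilde S=r^2Sr^{-2}=\cos\frac12\sech\frac{P+i}2$, we compute
\begin{gather*}
(i\partial_t+\Delta-r^{-2})q^\sharp=(1-S)(Nq)+r^{-2}H,\\
H=-q^\sharp+(1-\tilde S)(r^2Vq)+(S-\tilde S)P^2q .
\end{gather*}
Here $|H|_2\les n_0$, that is, $\|r\cdot r^{-2}H\|\les n_0$. For functions $\psi=e^{i\theta}\psi(r)$ on $\R^2$ one has the smoothing estimate $\||x|^{-1}e^{it\Delta}\psi\|_{L^2_{t,x}}\les\|\psi\|_{L^2}$; see \cite{BPST}. We apply its dual, the Strichartz estimates and the Christ--Kiselev lemma \cite{CK} to $e^{i\theta}q^\sharp$. This gives
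$$\|q^\sharp\|_{L^4_{t,x}}\les\delta+\|n_0\|_{L^2(I)}+\|Nq\|_{L^{4/3}_{t,x}}.$$
Together with \eqref{s1}, we get $X\les\delta+X^{3/2}+X^3$. Continuity in the length of $I$ yields $X\les\delta$.
\end{proof}

\subsection{Control of the self-similar region}
\begin{lemma}\label{mass}
The function $n_1(t)=t^{-1/2}\|q(t)\|_{L^2(r\le2\sqrt t)}$ satisfies $\int_In_1^2dt\les\delta^2$.
\end{lemma}
\begin{proof}
Let $M(t)=\int q(\sqrt t\,y,t)\vartheta(y)dy$. Then $t|M|^2\les\delta^2$, and
$$tM'=\int\Big(\tfrac12\partial_\xi q+iy^{-2}\partial_\xi^2q-it(V+N)q\Big)\vartheta\,dy=O(n_0+\delta\|N\|)=O(n).$$
Since $\int_I|M|^2dt=[t|M|^2]_{\partial I}-2\re\int_It\bar MM'dt$, we get $\|M\|_{L^2(I)}\les\delta$. The bound $|q^\sharp|_2+|PSq|_2\les n_0$ implies $|Sq-M|\les n_0\jb{\ln y}^{1/2}$. Therefore $n_1\les|M|+n_0$.
\end{proof}

The logarithm in \eqref{crit} comes from the functional
$$\Xi(\varrho,t)=\int_0^\infty(1+v_3)\,p\,\chi(r/\varrho)\,dr .$$

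\begin{lemma}\label{Xi}
Let $q_\varrho=\|q\|_{L^2(r\le2\varrho)}$. Then $|\partial_t\Xi|\les n+q_\varrho/\varrho$ for all $\varrho>0$. If $\varrho\ge\ell$, then
$$|\varrho\,\partial_\varrho\Xi|\les\ell+\varrho q_\varrho,\qquad\Xi=z\Lambda+O(\varrho q_\varrho)\quad\text{with}\quad\Lambda\sim\ln(2+\varrho/\ell).$$
\end{lemma}
\begin{proof}
If $\varrho\ge\ell$ and $r\le2\varrho$, then $rT\les q_\varrho$. So Lemma \ref{static} gives
$$(1+v_3)p=\frac{4r^3z}{(r^2+\ell^2)^2}+O(q_\varrho).$$
This proves the last two assertions. Next, by \eqref{comp},
$$\partial_t\big((1+v_3)p\big)=-iA(1+v_3)p-iv_3(1+v_3)\tau-p\im(\tau\bar p).$$
The coefficients of $\tau$ and $\bar\tau$ are $O(1+v_3)$, and their $r$ derivatives are $O(|p||q|+|p|^2/r)$. Insert $\tau=q_r+(1-v_3)q/r$, integrate by parts, and use $1-v_3^2=|p|^2$. We get
$$|\partial_t\Xi|\les\int_0^\infty|p|\Big(|A|+|q|^2+\frac{|p||q|}r\Big)dr+\frac{q_\varrho}\varrho\les\|p/r\|\big(\|A\|+\|B\|\big)+\frac{q_\varrho}\varrho .$$
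The energy bounds $\|p/r\|$, and \eqref{n} concludes the proof.
\end{proof}

\subsection{Proof of the theorem and of Corollary \ref{cor}}
First let $u$ be smooth on $[t_2,t_0]$, with $\|q\|\le\delta\le\delta_0$. Let $0<t_2<t_1<t_0$, and assume $\ell(t_2)\le\delta^2\sqrt{t_1}$.

Fix $t\in[t_1,t_0]$ and put $\varrho=\max(\sqrt t,\ell(t))$. Lemma \ref{Xi} gives $|\Xi(\varrho,t_2)|\les\delta\varrho$. Integrating $\partial_t\Xi$ and using Proposition \ref{st}, we get $|\Xi(\varrho,t)|\les\delta\varrho$. By Lemma \ref{Xi} again, $\ell(t)\les\delta\varrho$. For $\delta_0$ small this forces $\varrho=\sqrt t$. Thus $\Xi_0(t)=\Xi(\sqrt t,t)$ satisfies
$$\ell(t)+|\Xi_0(t)|\les\delta\sqrt t,\qquad t_1\le t\le t_0 .$$
Lemma \ref{Xi} also gives
$$\frac\ell t\ln\Big(e+\frac t{\ell^2}\Big)\les\frac{|\Xi_0|}t+n_1,\qquad|\Xi_0'|\les n+n_1+\frac\ell t .$$
On $(t_1,t_0)$, Hardy's inequality reads $\|\Xi_0/t\|_{L^2}\le t_1^{-1/2}|\Xi_0(t_1)|+2\|\Xi_0'\|_{L^2}$. With Proposition \ref{st} and Lemma \ref{mass}, it yields
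\begin{equation}\label{fin}
\Big\|\frac\ell t\ln\Big(e+\frac t{\ell^2}\Big)\Big\|_{L^2(t_1,t_0)}\les\delta+\Big\|\frac\ell t\Big\|_{L^2(t_1,t_0)}.
\end{equation}
Since $t/\ell^2\gtrsim\delta_0^{-2}$, the last term is absorbed by the left side.

Now let $u$ be as in Theorem \ref{T2}. Take $\delta=2\|q\|$, which is positive because $u$ is not static. Fix $t_1$. By the blow up criterion, there is $t_2<t_1$ with $s(u(t_2))$ as small as we wish. Approximate $u(t_2)$ in $\Sigma$ by smooth maps. By the local theory and Lemma \ref{smooth}, the corresponding solutions are eventually smooth on $[t_2,t_0]$ and converge to $u$ there. Their scales are uniformly comparable to $s(u(t))$. So the left side of \eqref{fin} is $O(\delta)$ for $u$ as well. Letting $t_1\to0$ proves Theorem \ref{T2}, because $\pi\delta^2=4(E(u)-4\pi)$.\qed

\begin{proof}[Proof of Corollary \ref{cor}]
Suppose the solution exists. After rotation and dilation by $\mu(t)$, the maps $u(t)$ converge to $\phi$ weakly in $\dot H^1$, hence locally uniformly away from the origin. Thus $s(u(t))\sim\mu(t)$, and Theorem \ref{T2} gives \eqref{crit}.

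Conversely, assume \eqref{crit}. By the smooth variation theorem \cite[Theorem 1.8.2]{BGT}, there is a smooth $\tilde\mu=(1+o(1))\mu$ such that $t\tilde\mu'/\tilde\mu$ converges and all its $t\partial_t$ derivatives tend to zero. By \eqref{crit}, the limit is at least $1/2$. Apply Theorem \ref{T1} to $\tilde\mu$ and $\alpha=\alpha_0\ln t$. Replacing $\tilde\mu$ by $\mu$ changes the harmonic map by $o(1)$ in $\dot H^1$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BPT} Bejenaru, I.; Pillai, M.; Tataru, D., Near soliton evolution for 2-equivariant Schr\"odinger maps in two space dimensions, arXiv:2408.16973.
\bibitem{BT} Bejenaru, I.; Tataru, D., Near soliton evolution for equivariant Schr\"odinger maps in two spatial dimensions, Mem. Amer. Math. Soc. 228 (2014), no. 1069.
\bibitem{BGT} Bingham, N.; Goldie, C.; Teugels, J., Regular Variation, Cambridge University Press, 1987.
\bibitem{BPST} Burq, N.; Planchon, F.; Stalker, J.; Tahvildar-Zadeh, A. S., Strichartz estimates for the wave and Schr\"odinger equations with the inverse-square potential, J. Funct. Anal. 203 (2003).
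\bibitem{CSU} Chang, N.-H.; Shatah, J.; Uhlenbeck, K., Schr\"odinger maps, Comm. Pure Appl. Math. 53 (2000).
\bibitem{CK} Christ, M.; Kiselev, A., Maximal functions associated to filtrations, J. Funct. Anal. 179 (2001).
\bibitem{DW} Ding, W.; Wang, Y., Local Schr\"odinger flow into K\"ahler manifolds, Sci. China Ser. A 44 (2001).
\bibitem{DHKS} Donninger, R.; Huang, M.; Krieger, J.; Schlag, W., Exotic blowup solutions for the $u^5$ focusing wave equation in $\R^3$, Michigan Math. J. 63 (2014).
\bibitem{GaK} Gao, C.; Krieger, J., Optimal polynomial blow up range for critical wave maps, Commun. Pure Appl. Anal. 14 (2015).
\bibitem{GV} Ginibre, J.; Velo, G., On a class of nonlinear Schr\"odinger equations II, J. Funct. Anal. 32 (1979).
\bibitem{GKT} Gustafson, S.; Kang, K.; Tsai, T.-P., Asymptotic stability of harmonic maps under the Schr\"odinger flow, Duke Math. J. 145 (2008).
\bibitem{GNT} Gustafson, S.; Nakanishi, K.; Tsai, T.-P., Asymptotic stability, concentration, and oscillation in harmonic map heat-flow, Landau--Lifshitz, and Schr\"odinger maps on $\R^2$, Comm. Math. Phys. 300 (2010).
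\bibitem{J} Jendrej, J., Construction of two-bubble solutions for the energy-critical NLS, Anal. PDE 10 (2017).
\bibitem{JLR} Jendrej, J.; Lawrie, A.; Rodriguez, C., Dynamics of bubbling wave maps with prescribed radiation, arXiv:1908.08512.
\bibitem{JXYZ} Jendrej, J.; Xu, J.; Yuan, X.; Zhao, L., Quantized slow blowup dynamics for the energy-critical Schr\"odinger map flow, arXiv:2610.20313.
\bibitem{KKO} Kim, K.; Kwon, S.; Oh, S.-J., Blow-up dynamics for radial self-dual Chern--Simons--Schr\"odinger equation with prescribed asymptotic profile, arXiv:2409.13274.
\bibitem{KS} Krieger, J.; Schlag, W., Full range of blow up exponents for the quintic wave equation in three dimensions, arXiv:1212.3795.
\bibitem{KST} Krieger, J.; Schlag, W.; Tataru, D., Renormalization and blow up for charge one equivariant critical wave maps, Invent. Math. 171 (2008).
\bibitem{McG} McGahagan, H., An approximation scheme for Schr\"odinger maps, Comm. Partial Differential Equations 32 (2007).
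\bibitem{MRR} Merle, F.; Rapha\"el, P.; Rodnianski, I., Blowup dynamics for smooth data equivariant solutions to the critical Schr\"odinger map problem, Invent. Math. 193 (2013).
\bibitem{P} Perelman, G., Blow up dynamics for equivariant critical Schr\"odinger maps, Comm. Math. Phys. 330 (2014); arXiv:1212.6709.
\bibitem{RS} Rapha\"el, P.; Szeftel, J., Existence and uniqueness of minimal blow-up solutions to an inhomogeneous mass critical NLS, J. Amer. Math. Soc. 24 (2011).
\bibitem{Sh} Shimizu, I., Remarks on local theory for Schr\"odinger maps near harmonic maps, arXiv:1806.02365.
\bibitem{So} Soffer, A., Monotonic local decay estimates, arXiv:1110.6549.
\bibitem{SSB} Sulem, P.-L.; Sulem, C.; Bardos, C., On the continuous limit for a system of classical spins, Comm. Math. Phys. 107 (1986).
\end{thebibliography}
\end{document}
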